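# On the Stability of the Hodge Filtration

Claude

*Autonomous unpublished manuscript*

Let $(M,F)$ be the filtered $\mathcal D$-module underlying a polarizable algebraic Hodge module, for instance the intersection complex of a singular variety. See [15], [16]. Even when $M$ is known explicitly, $F$ is hard to recognize. It comes from a variation of Hodge structure on an open set, and is carried across the singularities by the $V$-filtration of an auxiliary function. Brylinski [2] proposed to recover $F$, for intersection complexes, from the microlocal order of Kashiwara and Kawai [9]. M. Saito [17] disproved this for cones over smooth hypersurfaces. He verified a modified statement for these cones and left the general case open.

In this paper we show that the microlocal order characterizes $F$ on each simple factor of $M$, for arbitrary singularities and coefficients. The order defines a degree on submodules of the graded module of any good filtration, and the Hodge filtration is the only stable one.

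It is convenient to work with cones. Let $X=\mathbb C^n$ with $n\ge2$, let $D$ be its Weyl algebra, and put $S=\operatorname{Gr}^FD=\mathbb C[x,\xi]$ and $\theta=\sum x_i\partial_i+n/2$. A $D$-module is *monodromic* if $M=\bigoplus_\lambda M^\lambda$ with $\theta-\lambda$ nilpotent on $M^\lambda$. All filtrations and submodules will be homogeneous.

By a *simple Hodge module* we mean a filtered module $(M,F)$, with $M$ simple, which is a direct summand of the filtered module underlying a monodromic pure Hodge module. This covers the general case. A polarizable Hodge module on a quasiprojective variety can be extended to $\mathbb P^{n-1}$, pulled back to $X\setminus\{0\}$, and extended to $X$. The result is a direct sum of simple Hodge modules (see (1.1)), and the original filtration is recovered on the charts $x_i=1$.

Let $K$ be the filtration of $M$ by microlocal order (see (1.4)). It is indexed by rational numbers, and depends only on the $D$-module. For a good filtration $G$ and a submodule $E'\subset\operatorname{Gr}^GM$, put
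$$P(E')=\sum_{a,\lambda}\dim(\operatorname{Gr}^K_aE')^\lambda\,e^{-as-(a+\lambda)u}.$$
Expand this series at $s=u=0$ into homogeneous terms. We write $\operatorname{rk}E'$ for the term of degree $-n$, and $\deg E'$ for the term of degree $1-n$. The first is the multidegree of the cycle of $E'$. The second has the form (see (2.2))
$$\deg E'=\sum_{i=0}^{n-1}d_i(E')\,u^{-i}s^{-(n-1-i)},\qquad d_i(E')\in\mathbb Q.$$
Inequalities between such expressions are meant coefficientwise.

**0.1. Theorem.** *Let $(M,F)$ be a simple Hodge module, or the filtered module underlying a monodromic mixed Hodge module. Put $E=\operatorname{Gr}^FM$. Then $\deg E=0$, and $\deg E'\le0$ for every submodule $E'\subset E$. If $M$ is simple and $\deg E'=0$, then $E'=0$ or $\dim E/E'\le n-2$.*

This property determines $F$, and it can also be expressed as a variational principle. For a good filtration $G$, let $\Phi(G)$ be the term of degree $1-n$ of
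$$T(G)=\sum_{p,a,\lambda}(p-a)\dim(\operatorname{Gr}^K_a\operatorname{Gr}^G_pM)^\lambda\,e^{-as-(a+\lambda)u}.$$
Write $\deg_1$ and $\Phi_1$ for the values at $s=u=1$. We call an $S$-module *unmixed* if it has no nonzero submodule of dimension $<n$.

**0.2. Theorem.** *Let $(M,F)$ be a simple Hodge module. Then $\Phi(G)\ge\Phi(F)$ for every good filtration $G$ of $M$. If $\operatorname{Gr}^GM$ is unmixed, the following are equivalent.*

(a) *$G$ is the Hodge filtration, up to a shift.*

(b) *$\deg_1E'\le0$ for every submodule $E'\subset\operatorname{Gr}^GM$.*

(c) *$G$ minimizes $\Phi_1$.*

Conditions (b) and (c) involve neither a polarization, nor a resolution, nor the generic variation of Hodge structure. In particular, whenever a proposed good filtration with unmixed graded module is not a shift of $F$, a submodule of positive degree accounts for the failure.

Such a submodule also tells us how to correct the filtration. The *modification* of $G$ along $E'\subset\operatorname{Gr}^GM$ is the good filtration whose $p$-th step is the inverse image of $E'_{p+1}$ in $G_{p+1}M$.

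**0.3. Theorem.** *Start with any good filtration of a simple Hodge module. Modify it repeatedly along nonzero submodules $E'$ satisfying $\deg_1E'>0$ or $\dim E'<n$. For any choice of these submodules the process terminates, and it ends at the Hodge filtration up to a shift.*

The mechanism is already visible in one variable. Let $G$ be the filtration of $\mathbb C[x^{\pm1}]x^\gamma$ generated by $x^\gamma$, where $\gamma\in\mathbb Q\setminus\mathbb Z$. Its graded module is $\mathbb C[x,\xi]/(x\xi)$. The submodules generated by $\xi$ and $x$ have degrees $\gamma$ and $-\gamma-1$, and $\Phi(G)=\gamma(\gamma+1)/2$ up to a constant. So stability selects $-1<\gamma<0$.

It was known that $F$ is unique up to a shift when $M$ is simple, by [4, 1.13] and [15]. The closest results to ours concern variations of Hodge structure.

- Simpson [19] proved stability of the associated parabolic Higgs bundle on a curve. Mochizuki [13, 5.1] treated normal crossing boundaries.
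- Simpson [20] recovered the Hodge filtration of an irreducible flat bundle on a curve by destabilizing modifications. These were extended to $\mathcal O$-coherent sheaves in higher dimension in [10], [12]. The modifications in (0.3) are his.
- Negativity of kernels of Kodaira–Spencer maps, as in [1], [14], is related to the inequality in (0.1).

Theorem (0.1) treats all components of the characteristic variety together, whatever their codimension in $X$ and however they meet. The definition of $\Phi$ is modeled on the Donaldson–Futaki invariant [6]. We do not determine which stable $S$-modules come from Hodge modules, and we do not assert the modified conjecture mentioned in [17] in its literal form.

The proof of (0.1) is by induction on $n$, starting from [19]. The Fourier transform exchanges $s$ and $u$, and a general hyperplane section lowers the index $i$ of $d_i$. (Similar operations are used in [5] to compute Hodge data on the line.) The difficulty is that every hyperplane through the origin may be characteristic there. We show that the resulting error is itself a degree coefficient of another submodule, so it has the right sign. See (4.1).

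In §1 we recall the microlocal order, and in §2 we study the degree. In §3 we prove (0.1) for $n=2$, and in §4 for all $n$. In §5 we deduce (0.2) and (0.3).

## 1. Microlocal Order

**1.1.** Let $(M,F)$ be as in (0.1), and $E=\operatorname{Gr}^FM$. The filtration $F$ is homogeneous ([3, 1.5], [18]). The module $E$ is Cohen–Macaulay of dimension $n$ ([15, 5.1.13]), hence unmixed.

If $(M,F)$ underlies a pure Hodge module, it is a direct sum of simple Hodge modules. Indeed, the generic variation on each strict support is a direct sum of complex variations with irreducible monodromy [4, 1.13]. The projectors extend to $M$ and preserve $F$ by [15, 3.2.2]. By the Krull–Schmidt theorem, any filtered direct summand is also a sum of simple Hodge modules.

Let $y$ be a linear coordinate, and $\eta$ the symbol of $\partial_y$. We index the filtration $V$ along $y=0$ so that $y\partial_y+\frac12-\beta$ is nilpotent on $\operatorname{Gr}_V^\beta$. It induces a filtration of $E$, and
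$$
y:V^\beta E\xrightarrow{\sim}V^{\beta+1}E\quad(\beta>-\tfrac12),\qquad
\eta:\operatorname{Gr}_V^\beta E\xrightarrow{\sim}\operatorname{Gr}_V^{\beta-1}E\quad(\beta<\tfrac12).\tag{1.1.1}
$$
For $|\beta|\le\frac12$, the $\operatorname{Gr}_V^\beta(M,F)$ are summands of the nearby and vanishing cycles. These are exact functors of mixed Hodge modules. The maps $\partial_y$ and $y$ between $\operatorname{Gr}_V^{1/2}M$ and $\operatorname{Gr}_V^{-1/2}M$ are strict for $F$. If $M$ is simple and not supported in $y=0$, then
$$
\eta:\operatorname{Gr}_V^{1/2}E\to\operatorname{Gr}_V^{-1/2}E\ \text{ is surjective},\qquad
y:\operatorname{Gr}_V^{-1/2}E\to\operatorname{Gr}_V^{1/2}E\ \text{ is injective}.\tag{1.1.2}
$$
See [15], [16], or the summary in [17, (1.2)], where $\alpha=\beta+\frac12$.

**1.2.** A *component* will mean the prime ideal $\mathfrak p\subset S$ of an irreducible component of the characteristic variety. It defines the conormal variety of a cone $Z_{\mathfrak p}\subset X$. The ideals $(x)$ and $(\xi)$ correspond to $Z_{\mathfrak p}=\{0\}$ and $Z_{\mathfrak p}=X$.

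Give $x_i$ weight $1$ and $\xi_i$ weight $-1$. Let $S_{\mathfrak p}$ be the localization of $S$ at the bihomogeneous elements outside $\mathfrak p$, and $D_{\mathfrak p}$ the corresponding graded microlocalization of $D$ (cf. [7]). We use Weyl symbols. Thus an element of $D_{\mathfrak p}$ of given weight is a series $\sum_{j\le m}g_j$, where $g_j\in S_{\mathfrak p}$ has that weight and has $\xi$-degree $j$. The product is the Moyal product
$$g\star h=gh+\tfrac12\{g,h\}+\cdots,\qquad\{\xi_i,x_i\}=1.$$
The ring $D_{\mathfrak p}$ and its Rees ring are graded noetherian. The functor $M\mapsto M_{\mathfrak p}=D_{\mathfrak p}\otimes_DM$ is exact, also on Rees modules. So it commutes with $\operatorname{Gr}$, and with finite sums and intersections of good filtrations.

An *Euler symbol* is an element $\varepsilon\in\mathfrak pS_{\mathfrak p}$ of weight $0$ and $\xi$-degree $1$ such that
$$\{\varepsilon,g\}\equiv-jg\pmod{\mathfrak p}\quad\text{for all }g\text{ of }\xi\text{-degree }j.$$
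Two Euler symbols differ by an element of $\mathfrak p^2S_{\mathfrak p}$.

To construct one, put $Z=Z_{\mathfrak p}$ and $c=\operatorname{codim}Z$. Near the generic point of $Z$, choose a vector field $v$ of weight $0$ which vanishes on $Z$ and acts as the identity on $I_Z/I_Z^2$. Its principal symbol is an Euler symbol. As an element of $D_{\mathfrak p}$ this symbol equals $v+\frac12\operatorname{div}v$, and $\operatorname{div}v\equiv c$ modulo $I_Z$.

The following is a form of the construction in [9, §5.1].

**1.3. Proposition.** *The module $M_{\mathfrak p}$ has a unique good filtration $K$, indexed by $\frac1N\mathbb Z$ for some $N$, such that*

(a) *$\mathfrak p$ annihilates $\bigoplus_aK_a/K_{a-1}$,*

(b) *$\varepsilon+a$ is nilpotent on $\operatorname{Gr}^K_a=K_a/K_{<a}$.*

*Proof.* Given (a), condition (b) does not depend on $\varepsilon$. Indeed, if $g,h\in\mathfrak pS_{\mathfrak p}$ have $\xi$-degrees adding up to $1$, then $gh\equiv\frac12(g\star h+h\star g)$ modulo $F_{-1}D_{\mathfrak p}$. So $gh$ maps $K_a$ into $K_{a-1}$.

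The ideal $\mathfrak pS_{\mathfrak p}$ is generated by $I_Z$ and the symbols of vector fields tangent to $Z$. Hence (a) and (b) are equivalent to
$$
\begin{gathered}
I_ZK_a\subset K_{a-1},\qquad\text{vector fields tangent to }Z\text{ preserve }K_a,\\
v+\tfrac c2+a\ \text{ is nilpotent on }\operatorname{Gr}^K_a.
\end{gathered}\tag{1.3.1}
$$

Let $K,K'$ be two such filtrations, and take $b$ minimal with $K_a\subset K'_{a+b}$ for all $a$. Then some map $\operatorname{Gr}^K_a\to\operatorname{Gr}^{K'}_{a+b}$ is nonzero. It commutes with $\varepsilon$, so $b=0$. By symmetry $K=K'$.

For existence, if $c=0$ we take $K_a=M_{\mathfrak p}$ for $a\ge0$ and $K_a=0$ for $a<0$. Assume $c>0$. Let $V$ be the rational $V$-filtration along the smooth part of $Z$ (see [3, §2]), indexed by the eigenvalues of $v+\frac c2$. Put
$$K_a=\sum_{j-\beta\le a}F_jD_{\mathfrak p}\cdot V^\beta M.$$
By [9, 5.1.11], applied to an extension of $M$ to $\mathbb P^n$, there is a good filtration $G$ whose graded module is annihilated by the ideal of the characteristic variety. It is homogeneous because this ideal contains $\sum x_i\xi_i$.

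The localization of $G$ is preserved by $V^0D$. Moreover $V^iD\subset F_{-i}D_{\mathfrak p}\cdot V^0D$, since a constant vector field not tangent to $Z$ is invertible in $D_{\mathfrak p}$. As $V$ is finitely generated, $K$ is contained in a shift of $G$. So $K$ is good.

The first two conditions of (1.3.1) follow by taking commutators, and this gives (a). For $Q\in F_jD_{\mathfrak p}$ and $m\in V^\beta M$ we have
$$(\varepsilon+j-\beta)Qm=Q(\varepsilon-\beta)m+([\varepsilon,Q]+jQ)m.$$
The last term lies in $K_{j-\beta-1}$ by (a). This gives (b). ∎

**Remarks.** (i) By uniqueness, $K$ induces the filtration $K$ on submodules and quotients.

(ii) On $\operatorname{Gr}^K_aM^\lambda_{\mathfrak p}$ we have $a=0$ if $\mathfrak p=(\xi)$, and $a+\lambda=0$ if $\mathfrak p=(x)$. In the second case $\varepsilon=\theta$.

**1.4.** Define $K_aM$ as the set of elements whose image lies in $K_aM_{\mathfrak p}$ for every component $\mathfrak p$. Since $E$ is unmixed, $F$ is recovered from its localizations in the same way. So $K$ lies between two shifts of $F$, and is good.

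Its localization at $\mathfrak p$ is the filtration of (1.3). To see this, choose a bihomogeneous $g\notin\mathfrak p$ lying in all the other components. Multiplication by a high power of $g$ is invertible at $\mathfrak p$, and by (a) it forces the required order conditions at the other components.

We fix $N$ so that all the indices $a$ and all the eigenvalues $\lambda$ lie in $\frac1N\mathbb Z$.

## 2. Degree

**2.1.** Let $G$ be a good filtration of $M$. The module $\operatorname{Gr}^GM$ has a finite filtration by submodules
$$U_w\operatorname{Gr}^GM=\bigoplus_p\operatorname{Im}(K_{p+w}M\cap G_pM\to\operatorname{Gr}^G_pM).$$
We give each subquotient $E'$ the induced filtration. Then $P(E')$ is defined, and is additive in exact sequences of subquotients. Let
$$H(E')=\sum_{p,\lambda}\dim(E'_p)^\lambda\,e^{-ps-(p+\lambda)u}$$
be the ordinary Hilbert series. Here $x_i$ contributes $e^{-u}$ and $\xi_i$ contributes $e^{-s}$. We have $P(E')=\sum_we^{-w(s+u)}H(\operatorname{Gr}^U_wE')$. Writing $H(E')_{1-n}$ for the term of degree $1-n$, we get
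$$\deg E'=H(E')_{1-n}-(s+u)\sum_ww\operatorname{rk}\operatorname{Gr}^U_wE'.\tag{2.1.1}$$

So the degree depends on $K$ only through its localizations at the components, and enlarging the $U_wE'$ can only increase it. Also $\deg\operatorname{Gr}^GM$ is independent of $G$. By Remark (i) after (1.3), it is additive in exact sequences of $D$-modules.

**2.2. Lemma.** (i) *$\deg E'$ has the form stated in the introduction, with $d_i(E')\in\frac1{2N}\mathbb Z$.*

(ii) *If $\dim E'<n$, then $\deg E'\ge0$, with equality if and only if $\dim E'\le n-2$.*

(iii) *For $i\ge1$, $d_i(E')$ depends only on the restriction of $(E',U)$ to $x\ne0$.*

*Proof.* Pass to an initial module of $\operatorname{Gr}^KE'$ and decompose its monomial basis. This writes $P(E')$ as a finite sum of terms
$$e^{-as-bu}(1-e^{-u})^{-i}(1-e^{-s})^{-j},$$
where $a,b\in\frac1N\mathbb Z$ and the maximum of $i+j$ is $\dim E'$. A term with $i+j=n-1$ contributes $u^{-i}s^{-j}$ to the degree. This proves (ii).

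A term with $i+j=n$ contributes
$$\big((\tfrac i2-b)u+(\tfrac j2-a)s\big)u^{-i}s^{-j}.$$
If $i=0$, the part of $\operatorname{Gr}^KE'$ of $x$-degree $b$ has positive rank over $\mathbb C[\xi]$, so it survives at $(x)$. Hence $b=0$ by Remark (ii) after (1.3). Similarly $a=0$ if $j=0$. Thus $us^{-n}$ and $su^{-n}$ do not occur, which proves (i).

Finally, a module supported on $x=0$ gives only terms with $i=0$. Together with (2.1.1), this proves (iii). ∎

**2.3.** Let $0\to M'\to M\to M''\to0$ be exact and strict for $F$. Assume that, at every component, the filtration $U$ of $\operatorname{Gr}^FM'$ is induced by that of $\operatorname{Gr}^FM$. The map $\operatorname{Gr}^FM\to\operatorname{Gr}^FM''$ preserves $U$ at every component. So (2.1.1) gives, for $E'\subset\operatorname{Gr}^FM$,
$$\deg E'\le\deg(E'\cap\operatorname{Gr}^FM')+\deg\operatorname{Im}(E'\to\operatorname{Gr}^FM'').\tag{2.3.1}$$
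The assumption holds wherever the sequence splits as filtered modules. It also holds at $(x)$ and $(\xi)$, where $U$ is determined by the bigrading.

**2.4.** Let $M^\vee$ be the Fourier transform of $M$, a module on the dual space $X^\vee$. It has the same underlying space as $M$, with $(M^\vee)^{-\lambda}=M^\lambda$. By [3, 1.4] (see also [18]), the Fourier transform of a monodromic mixed Hodge module is a mixed Hodge module, with
$$F_p(M^\vee)^{-\lambda}=F_{p-\lceil\lambda+n/2\rceil}M^\lambda.$$
Pure modules go to direct sums of pure modules, so simple Hodge modules go to simple Hodge modules. The modules $\operatorname{Gr}^FM^\vee$ and $\operatorname{Gr}^FM$ have the same submodules, with $x$ and $\xi$ exchanged up to sign.

The Moyal product is invariant under this exchange, and $\varepsilon-\sum x_i\xi_i$ is an Euler symbol on $X^\vee$. By the uniqueness in (1.3), $K_a(M^\vee)^{-\lambda}=K_{a-\lambda}M^\lambda$. Hence the Fourier transform exchanges $s$ and $u$ in $P(E')$, and
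$$d_i(E'^\vee)=d_{n-1-i}(E').\tag{2.4.1}$$

We say that $E'\subset E$ is *zero* at $\mathfrak p$ if $E'_{\mathfrak p}=0$, and *full* at $\mathfrak p$ if $E'_{\mathfrak p}=E_{\mathfrak p}$. It is *uniform* on a set of components if it is zero at all of them or full at all of them. By (2.2)(ii), and since $E$ is unmixed, the last assertion of (0.1) says that a submodule of degree $0$ is uniform on the set of all components.

## 3. Two-Dimensional Case

**3.1.** Assume $n=2$. Then $M$ is smooth outside finitely many lines $\ell_i$ through the origin. Let $V_i$ be the filtration $V$ along $\ell_i$.

On $X\setminus\{0\}$, consider the filtration equal to $\bigcap_iV_i^{-a}M$ for $a\ge0$ and to $0$ for $a<0$. It is good, and it satisfies (1.3.1) at every component other than $(x)$. By (2.1.1) we may use any good extension of it in place of $K$ to compute $d_1$.

**3.2. Proposition.** *Let $M$ be a simple Hodge module on $\mathbb C^2$, and $E'\subset E$. Then $d_1(E')\le0$ and $d_1(E)=0$. If $d_1(E')=0$, then $E'$ is uniform on the components other than $(x)$.*

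*Proof.* We work on $X\setminus\{0\}$, and may assume $M$ is not supported at the origin. The eigenvalues $\lambda$ lie in one class modulo $\mathbb Z$. For a finitely generated $\mathbb C[x]$-module $Q$ graded by this class, write $\dim Q^\lambda=r\lambda+\chi(Q)$ for $\lambda\gg0$. Then
$$\sum_\lambda\dim Q^\lambda e^{-\lambda u}=ru^{-2}+\chi(Q)u^{-1}+O(1).$$
So $d_1(E')$ is the constant term at $s=0$ of $\sum_a\chi(\operatorname{Gr}^K_aE')e^{-as}$.

Put $L=\bigcap_iV_i^{>-1/2}M$. Let $m_i(\beta)$ be the length of $\operatorname{Gr}^\beta_{V_i}E'$ at the generic point of $\ell_i$. Below, $\gamma$ runs through $(-\frac12,\frac12]$.

By (1.1.1), $m_i(\gamma-k)$ is nondecreasing for $k\ge1$, and for $k\ge0$ if $\gamma<\frac12$. Let $m_i^\infty(\gamma)$ be its limit. The multiplicity of $E'$ along the conormal variety of $\ell_i$ is $\sum_\gamma m_i^\infty(\gamma)$. Since $\sum_{k\ge1}e^{(\gamma-k)s}$ has constant term $\gamma-\frac12$, we get
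$$
d_1(E')=\chi(E'\cap\operatorname{Gr}^FL)-\sum_{i,\gamma}\Big((\tfrac12-\gamma)m_i^\infty(\gamma)+\delta_i(\gamma)\Big),\tag{3.2.1}
$$
where $\delta_i(\gamma)=\sum_{k\ge1}\big(m_i^\infty(\gamma)-m_i(\gamma-k)\big)\ge0$.

Let $\bar E$ be the saturation of $E'\cap\operatorname{Gr}^FL$ in the vector bundle $\operatorname{Gr}^FL$, and define $\bar m_i(\gamma)$ from $\bar E$ in the same way. Then
$$\chi(E'\cap\operatorname{Gr}^FL)\le\chi(\bar E)-\sum_{i,\gamma}\big(\bar m_i(\gamma)-m_i(\gamma)\big).\tag{3.2.2}$$

If $M$ is supported on a line, then $L=0$. Otherwise $M$ restricts, on a general affine line $x_2=1$ minus the $\ell_i$, to a polarizable complex variation of Hodge structure. Its monodromy is irreducible, because the loop in a $\mathbb C^*$-orbit acts by a scalar.

The weight $\lambda$ part of $L$ is the Deligne extension of this variation to $\mathbb P^1$ with residues $\gamma-\frac12$ at the points $\ell_i$ and $1-\lambda$ at infinity. In its graded bundle, $\bar E$ defines a Higgs subbundle of some rank $r$ and of degree $r(\lambda-1)+\chi(\bar E)$. Its parabolic degree is therefore
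$$\operatorname{pardeg}\bar E=\chi(\bar E)-\sum_{i,\gamma}(\tfrac12-\gamma)\bar m_i(\gamma).\tag{3.2.3}$$
By Simpson's theorem [19], the parabolic Higgs bundle of an irreducible polarizable complex variation is stable of degree $0$ (see also [11, 4.1.4]). Thus $\operatorname{pardeg}\bar E\le0$, with equality exactly when $\bar E$ is $0$ or $\operatorname{Gr}^FL$.

Combining (3.2.1)–(3.2.3) gives
$$
d_1(E')\le\operatorname{pardeg}\bar E-\sum_{i,\gamma}\Big((\tfrac12+\gamma)\big(\bar m_i(\gamma)-m_i(\gamma)\big)+(\tfrac12-\gamma)\big(m_i^\infty(\gamma)-m_i(\gamma)\big)+\delta_i(\gamma)\Big).
$$
All three terms in the sum are nonnegative, so $d_1(E')\le0$. For $E'=E$ they all vanish and (3.2.2) is an equality, so $d_1(E)=0$.

Now assume $d_1(E')=0$. If $M$ is supported on a line, it has only one component other than $(x)$, and that component has multiplicity one. So we may assume $M$ has full support. There are two cases.

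If $\bar E=\operatorname{Gr}^FL$, then $m_i(\gamma)=\bar m_i(\gamma)$ for all $\gamma$. By (1.1.1) and (1.1.2), $E'$ is full at all components other than $(x)$.

If $\bar E=0$, then $m_i(\gamma)=0$, and $m_i^\infty(\gamma)=0$ for $\gamma<\frac12$. Moreover $m_i^\infty(\frac12)=m_i(-\frac12)\le m_i(\frac12)=0$ by (1.1.2). So $E'$ is zero at all components other than $(x)$. ∎

**3.3. Proof of (0.1) for $n=2$.** For simple $M$, apply (3.2) to $M$ and $M^\vee$, and use (2.4.1). This gives $\deg E=0$ and $\deg E'\le0$.

If $\deg E'=0$, then $E'$ is uniform on the components other than $(x)$, and also on those other than $(\xi)$. If there is a component different from both, these two sets meet. If there is none, $M$ is $\mathbb C[x]$ or $\mathbb C[\partial]$, and has only one component. In either case $E'$ is uniform.

For a mixed Hodge module, apply (2.3.1) to the weight filtration and to the decomposition of its graded pieces. The assumption of (2.3) holds along the lines. Indeed, $K$ is given there by $V_i$, and $\operatorname{Gr}^F\operatorname{Gr}^\beta_{V_i}$ is exact on mixed Hodge modules. ∎

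## 4. General Case

Assume $n\ge3$. Let $E'\subset E$ be such that $E/E'$ has no nonzero element annihilated by $(x)$. Choose general linear coordinates. Let $V$ be the filtration along $Y=\{x_n=0\}$, and put
$$
\begin{aligned}
M_1&=\operatorname{Ker}(\partial_n:\operatorname{Gr}_V^{1/2}M\to\operatorname{Gr}_V^{-1/2}M),\\
R&=\operatorname{Ker}(\xi_n:\operatorname{Gr}_V^{1/2}E'\to\operatorname{Gr}_V^{-1/2}E),\\
E^\flat&=S\cdot V^{>-1/2}E'.
\end{aligned}
$$
Then $M_1$ is a direct summand of a monodromic mixed Hodge module on $Y$. By strictness, $R\subset\operatorname{Gr}^FM_1$.

No component other than $(x)$ dominates $X^\vee$, so $Y$ is noncharacteristic for all of them. In particular, $V$ is the $x_n$-adic filtration outside the origin. There we have $M_1=M/x_nM$, $R=E'/x_nE'$ and $E^\flat=E'$.

**4.1. Proposition.** *With the above notation,*
$$d_i(E')=d_{i-1}(R)\quad(i\ge2),\qquad d_1(E')=d_0(R)+d_0(E^\flat).$$

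*Proof.* We first compute the Hilbert series of $E^\flat$. Since $x_n$ is general, it is a nonzerodivisor on $E/E'$. By (1.1.1) it therefore maps $V^\beta E'$ isomorphically onto $V^{\beta+1}E'$ for $\beta>-\frac12$. For these $\beta$ we have $V^\beta E^\flat=V^\beta E'$. We claim that
$$\operatorname{Gr}_V^{\gamma-k}E^\flat=\xi_n^k\operatorname{Gr}_V^\gamma E'\qquad(-\tfrac12<\gamma\le\tfrac12,\ k\ge1).\tag{4.1.1}$$

Write an element of $E^\flat$ as $\sum_{j\le k}\xi_n^je_j$, with $e_j\in V^{>-1/2}E'$ and $k$ minimal. If $k\ge1$, minimality gives $\xi_ne_k\notin V^{>-1/2}E$. So $e_k$ has exact $V$-order $\gamma\in(-\frac12,\frac12]$, and by (1.1.1) the element $\xi_n^ke_k$ has exact order $\gamma-k$. The remaining terms lie in $V^{>1/2-k}$. This proves (4.1.1).

Put $Q_\gamma=\operatorname{Gr}_V^\gamma E'$ for $|\gamma|<\frac12$, and $Q_{1/2}=\operatorname{Gr}_V^{1/2}E'/R$. These are finitely generated modules on $T^*Y$, supported on $x=0$. On $\operatorname{Gr}_V^\gamma$, the eigenvalue of $\theta$ exceeds that of the corresponding operator on $Y$ by $\gamma$. Hence
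$$
H(E^\flat)=\frac{e^{-u/2}}{1-e^{-u}}H(R)+\Big(\frac1{1-e^{-u}}+\frac1{e^s-1}\Big)\sum_\gamma e^{-\gamma u}H(Q_\gamma).
$$
Up to terms of degree $\ge1$, the two factors are $u^{-1}$ and $(s+u)/su$.

Let $\mathcal L$ be the vector space spanned by $u^{-1}s^{1-n}$ and $s^{-n}$. The term of degree $2-n$ of the last sum is a combination of $s^{2-n}$ and $us^{1-n}$. Therefore
$$H(E^\flat)_{1-n}-u^{-1}H(R)_{2-n}\in(s+u)\mathcal L.\tag{4.1.2}$$

Next we compare the orders outside $x=0$. We claim that $K$ induces on $M/x_nM$ the order filtration at each of its components there.

Condition (a) of (1.3) holds on a dense open subset of each irreducible component of the characteristic variety. On that subset $v+\frac c2+a$ is an $S$-linear endomorphism of $\operatorname{Gr}^KM$, so (1.3.1) holds on a smaller dense open subset. Since $Y$ is general, this smaller subset contains the generic points of the intersection with $\{x_n=0,\ x\ne0\}$, and $Y$ is transversal to $Z=Z_{\mathfrak p}$ at their images.

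By transversality, vector fields on $Y$ tangent to $Z\cap Y$ lift to vector fields tangent to both $Z$ and $Y$. We can also make $v$ tangent to $Y$ by subtracting $v(x_n)\tau$, where $\tau$ is tangent to $Z$ and $\tau(x_n)=1$. This does not change its action on $\operatorname{Gr}^K$, because $v(x_n)\in I_Z$. The codimension $c$ is unchanged. So (1.3.1) passes to $M/x_nM$, and the claim follows from uniqueness.

Outside $x=0$, the general form $x_n$ is a nonzerodivisor on $\operatorname{Gr}^UE'$ and on $\operatorname{Gr}^U(E/E')$. It is then a nonzerodivisor on every $M/(K_a+F_p)$ and every $E/(E'+U_w)$. So reduction modulo $x_n$ commutes with the intersections $K_a\cap F_p$ and $E'\cap U_w$. It follows that
$$\operatorname{Gr}^U_wR=\operatorname{Gr}^U_wE^\flat/x_n\operatorname{Gr}^U_wE^\flat$$
at every component of $M_1$ other than $(x)$.

For $\mathfrak p\ne(x)$, the module $S/(\mathfrak p,x_n)$ is finite over $T^*Y$, and its multidegree is $u$ times that of $S/\mathfrak p$. Cycles supported on $x=0$ contribute multiples of $s^{-n}$ on $X$, and multiples of $s^{1-n}$ on $Y$. Thus
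$$\operatorname{rk}\operatorname{Gr}^U_wE^\flat-u^{-1}\operatorname{rk}\operatorname{Gr}^U_wR\in\mathcal L.\tag{4.1.3}$$

By (2.1.1), (4.1.2) and (4.1.3), there are constants $A,B$ with
$$\deg E^\flat-u^{-1}\deg R=(s+u)(Au^{-1}s^{1-n}+Bs^{-n}).$$
By (2.2)(i), the left side has no term $us^{-n}$, and its coefficient of $s^{1-n}$ is $d_0(E^\flat)$. So $B=0$ and $A=d_0(E^\flat)$. Since $d_i(E^\flat)=d_i(E')$ for $i\ge1$ by (2.2)(iii), the assertion follows. ∎

**4.2. Proof of the first assertion of (0.1).** We use induction on $n$. Let $E'\subset E$ be any submodule. Saturating it with respect to $(x)$ does not change $d_i$ for $i\ge1$. So (4.1) and the inductive hypothesis give $d_i(E')\le0$ for $i\ge2$.

Since $n-1\ge2$, the same statement for $M^\vee$ shows that $d_0\le0$ on all submodules of $E$. This applies in particular to $E^\flat$. Hence $d_1(E')\le0$ by (4.1).

To prove $\deg E=0$, we may assume $M$ simple, by additivity. Take $E'=E$. Then $R=\operatorname{Gr}^FM_1$ has degree $0$, so $d_i(E)=0$ for $i\ge2$. By Fourier transform, $d_0(E)=0$. If $M$ is supported at the origin, then $d_1(E)=0$ by (2.2)(iii). Otherwise $E^\flat=E$ by (1.1.1) and (1.1.2), and (4.1) gives $d_1(E)=0$. ∎

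**4.3. Proof of the second assertion of (0.1).** Let $M$ be simple and $\deg E'=0$. We show that $E'$ is uniform, by induction on $n$. By (2.2)(ii) and (4.2), we may enlarge $E'$ so that $E/E'$ is unmixed.

Apply (4.1) to the saturation of $E'$ with respect to $(x)$. All terms on the right of (4.1) are $\le0$, so $\deg R=0$.

The projector defining $M$ commutes with the nilpotent part of the monodromy. So it preserves the weight filtration of the nearby cycles, and $M_1$ has a weight filtration whose graded pieces are direct sums of simple Hodge modules. At most one of these graded pieces is nonzero outside the origin. Hence (2.3.1) applies to a composition series refining this filtration, and the submodule induced by $R$ in each factor has degree $0$. By induction:

(4.3.1) *The submodule induced by $R$ in the graded module of each composition factor of $M_1$ is uniform.*

Let $Z$ and $Z^\vee$ be the supports of $M$ and $M^\vee$. Let $\mathcal A$ be the set of components whose image in $X$ has dimension $\ge2$, and define $\mathcal A^\vee$ in the same way using $X^\vee$. Since $n\ge3$, every component lies in $\mathcal A\cup\mathcal A^\vee$.

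Suppose $\dim Z\ge3$. The Lefschetz theorem for fundamental groups [8, Part II, 5.1] applies to a smooth open subset of the projectivization of $Z$. It shows that the local system of $M$ remains irreducible on the section by $Y$. So $M_1$ has exactly one composition factor $M_Y$ not supported at the origin. By (4.3.1):

(4.3.2) *If $\dim Z\ge3$, then $E'$ is uniform on $\mathcal A$.*

By Fourier symmetry, it is enough to treat the following three cases.

*Case 1: $Z^\vee$ is a hyperplane, or has codimension $\ge2$.* Then $(x)$ is not a component, and $Y$ is noncharacteristic everywhere. So $M_1=M/x_nM$ and $R=E'/x_nE'$.

The module $M_1^\vee$ is the direct image of $M^\vee$ under the general projection $X^\vee\to Y^\vee$. On $Z^\vee$ this projection is finite, and birational onto its image. Hence $M_1$ is simple. We have $\operatorname{rk}R=u\operatorname{rk}E'$ and $\operatorname{rk}\operatorname{Gr}^FM_1=u\operatorname{rk}E$, so (4.3.1) shows that $E'$ is uniform.

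*Case 2: $Z^\vee$ is a nonlinear hypersurface.* Neither $(x)$ nor the conormal variety of a line is a component, since their images in $X^\vee$ contain a hyperplane. So every component lies in $\mathcal A$. By (4.3.2) we may assume $\dim Z=2$, and then there is only one component.

The noncharacteristic restriction $M_1$ is semisimple, and is supported on a finite union of lines. So $M_1^\vee$ is a direct sum of modules of generic rank $\le1$, and its generic monodromy is abelian. It is also the direct image of $M^\vee$ under the finite map $Z^\vee\to Y^\vee$. Hence the irreducible local system of $M^\vee$ has abelian monodromy, and so has rank one. The only component thus has multiplicity one, and $E'$ is uniform.

*Case 3: $Z=X$ and $Z^\vee=X^\vee$.* By (4.3.2) for $M$ and $M^\vee$, the submodule $E'$ is uniform on $\mathcal A$ and on $\mathcal A^\vee$. Suppose it is not uniform on their union. Then the two sets are disjoint. By symmetry we may assume that $E'$ is zero on $\mathcal A$ and full on $\mathcal A^\vee$.

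By disjointness, $\mathcal A$ consists of $(\xi)$ and the conormal varieties of some hyperplanes $H_1,\dots,H_k$. The module $E/E'$ is supported on these, so it is annihilated by a nonzero homogeneous polynomial in $\xi_1,\dots,\xi_{n-1}$. The same holds for its subquotient $\operatorname{Gr}^FM_1/R$. Thus $R$ is full at $(x)$, while it is zero at $(\xi)$. By (4.3.1), $(x)$ is not a component of $M_Y$.

The support of $M_Y^\vee$ is therefore the union of the origin and the $k$ distinct lines dual to the $H_j\cap Y$. It is irreducible, so $k\le1$. Then the local system of $M$ extends to the complement of one hyperplane. In suitable coordinates $M=M'\boxtimes\mathbb C[x_2,\dots,x_n]$, which contradicts $Z^\vee=X^\vee$. ∎

## 5. Variational Principle

**5.1. Proposition.** *Let $M$ be as in (0.1), and let $G,G'$ be good filtrations. Put $E=\operatorname{Gr}^GM$ and*
$$E_k=\bigoplus_p\operatorname{Im}(G'_{p+k}M\cap G_pM\to\operatorname{Gr}^G_pM).$$
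*Then*
$$\Phi(G')\ge\Phi(G)-\sum_k\deg E_k.$$

*Proof.* The sum is finite, because $E_k=0$ for $k\ll0$, $E_k=E$ for $k\gg0$, and $\deg E=0$.

The filtrations $G'$ and $K$ induce filtrations of $E$. Let $\bar T$ be the series obtained from $(E,G',K)$ in the same way as $T(G')$ is obtained from $(M,G',K)$. On the degree $p$ part of $E_k/E_{k-1}$, the index of $G'$ is $p+k$. So
$$\bar T=T(G)+\sum_kkP(E_k/E_{k-1}).$$
Its term of degree $1-n$ is $\Phi(G)-\sum_k\deg E_k$.

To compare $\bar T$ with $T(G')$, put for $a\in\frac1N\mathbb Z$
$$Q_a=\bigoplus_q(G'_qE\cap K_aE)\big/\operatorname{Gr}^G(G'_qM\cap K_aM).$$
The part coming from $\operatorname{Gr}^G_p$ vanishes unless $q-p$ and $a-p$ lie in a fixed bounded set. For fixed values of these two differences, the sum over $p$ is a subquotient of $E$. So $\bigoplus_aQ_a$ is a finitely generated $S$-module of dimension $\le n$.

The spaces $K_aM^\lambda$ and $K_aE^\lambda$ have the same finite dimension. Summation by parts in $q$ gives
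$$\sum_qq\big(\dim\operatorname{Gr}^{G'}_qK_aM^\lambda-\dim\operatorname{Gr}^{G'}_qK_aE^\lambda\big)=\dim Q_a^\lambda.$$
Taking differences in $a$, we get
$$T(G')-\bar T=(1-e^{-(s+u)/N})\sum_{a,\lambda}\dim Q_a^\lambda\,e^{-as-(a+\lambda)u}.$$
The term of degree $1-n$ on the right is $(s+u)/N$ times a multidegree, so it is $\ge0$. ∎

**5.2. Proof of (0.2).** Apply (5.1) to the pair $(F,G)$, and use (0.1). This gives
$$\Phi(G)\ge\Phi(F)-\sum_k\deg E_k\ge\Phi(F),\tag{5.2.1}$$
where $E_k\subset E=\operatorname{Gr}^FM$ is induced by $G$.

The implication (a)⇒(b) is contained in (0.1). The implication (b)⇒(c) follows from (5.1) at $s=u=1$.

Assume (c). Then $\deg E_k=0$ for all $k$, by (5.2.1). By (0.1), after shifting $G$ we have $E_{-1}=0$ and $\operatorname{rk}E_0=\operatorname{rk}E$. The first equality means that $G_pM\subset F_pM$ for all $p$.

The resulting map $\operatorname{Gr}^GM\to\operatorname{Gr}^FM$ has image $E_0$. Its source and target have the same cycle, so its kernel has dimension $<n$. Since $\operatorname{Gr}^GM$ is unmixed, the map is injective. Hence $G=F$. ∎

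**5.3. Proof of (0.3).** Let $G'$ be the modification of $G$ along $E'$. The inclusions $G_p\subset G'_p\subset G_{p+1}$ form a single filtration. Passing from $G$ to $G'$ lowers the index by one on $E'$, and leaves it unchanged on $\operatorname{Gr}^GM/E'$. So $T(G')=T(G)-P(E')$, and
$$\Phi_1(G')=\Phi_1(G)-\deg_1E'.$$

By (2.2), each allowed modification either lowers $\Phi_1$ by at least $1/2N$, or leaves it unchanged and has $\dim E'<n$. Since $\Phi_1\ge\Phi_1(F)$, only finitely many modifications are of the first kind.

Those of the second kind strictly enlarge $G$ without changing its localizations. After the last modification of the first kind, all the filtrations are therefore contained in
$$\{m\in M:\ m\in G_pM_{\mathfrak p}\text{ for every component }\mathfrak p\}.$$
This is a good filtration, by the argument of (1.4). Its Rees module is noetherian, so the process terminates.

The final filtration has unmixed graded module and satisfies (b) of (0.2). It is therefore a shift of $F$. ∎
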